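\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\D}{\Delta}
\newcommand{\ul}{\underline{\lambda}}
\newcommand{\brF}{\breve F}
\newcommand{\tW}{\tilde W}
\newcommand{\RR}{\mathbb R}
\newcommand{\JJ}{\mathbb J}
\newcommand{\HH}{\mathbb H}
\newcommand{\bH}{\mathbf H}
\newcommand{\kk}{\mathbf k}
\newcommand{\Ql}{\overline{\mathbb Q}_l}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hk}{\mathrm{Hk}}
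\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\MV}{\mathrm{MV}}
\newcommand{\Irrt}{\mathrm{Irr}^{\mathrm{top}}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\rot}{\mathrm{rot}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Newton strata and semi-infinite orbits]{Newton strata, semi-infinite orbits and the Chen--Zhu conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that each Newton stratum in a Cartan double coset of a quasi-split group is piecewise isomorphic to an explicit union of semi-infinite orbits. On top-dimensional components this gives a canonical bijection of the kind conjectured by Chen and Zhu. For unramified groups we show that the two stratifications also define the same filtration on the intersection cohomology of the affine Schubert variety. Consequently, the orbits of top-dimensional components of an affine Deligne--Lusztig variety give, through their cycle classes, a basis of a weight space of the dual group.
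\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Background}
Affine Deligne--Lusztig varieties govern the Newton strata of Shimura varieties and of moduli spaces of shtukas. Chen and Zhu conjectured that their top-dimensional irreducible components, up to symmetry, correspond to Mirkovi\'c--Vilonen cycles of a certain weight. After the work of Xiao--Zhu \cite{XZ} and Hamacher--Viehmann \cite{HV}, Nie \cite{Nie} constructed such a bijection for all unramified groups. Zhou--Zhu \cite{ZZ} proved the equality of cardinalities, also for quasi-split groups, and He--Zhou--Zhu \cite{HZZ} showed that the stabilizers are very special parahoric subgroups.

These results compare two finite sets. In this paper we compare the two stratified spaces from which the sets arise.

\subsection{Main results}
Throughout, $F$ is a non-archimedean local field of any characteristic, $\brF$ is its completed maximal unramified extension, and $\s$ is the $q$-Frobenius. Loop groups and their quotients are viewed as perfect ind-schemes over $\kk=\overline{\mathbb F}_q$.

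Let $G$ be a quasi-split connected reductive group over $F$ with Borel subgroup $B=TU$. Let $K\subseteq G(\brF)$ be a $\s$-stable special parahoric subgroup whose vertex lies in the apartment of $T$. When $G$ is assumed unramified, $K$ is taken to be hyperspecial. We write $Y$ for the inertia coinvariants of $X_*(T)$, $Y^+$ for its dominant elements, $t^\la\in T(\brF)$ for a lift of $\la\in Y$, and $\rho$ for the half sum of the absolute positive roots. For $\mu\in Y^+$ put $\cG_\mu=Kt^\mu K$, and let $\Gr_\mu$ be the closure of $\cG_\mu/K$ in $\Gr=G(\brF)/K$.

The first stratification of $\cG_\mu$ is indexed by the poset $B(G)$ of $\s$-conjugacy classes $[b]$, which are classified by the Kottwitz point $\kappa(b)$ and the Newton point $\nu(b)$. Its strata are $\cN_\mu(b)=[b]\cap\cG_\mu$. The $\s$-centralizer $\JJ_b$ of $b$ acts on the affine Deligne--Lusztig variety
\[X_\mu(b)=\{hK\in\Gr;\ h^{-1}b\s(h)\in\cG_\mu\}.\]
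For $C$ in the set $\Irrt X_\mu(b)$ of top-dimensional components, let $\cN_C$ be the closure of $\{h^{-1}b\s(h);\ hK\in C\}$ in $\cN_\mu(b)$. This identifies $\JJ_b\backslash\Irrt X_\mu(b)$ with $\Irrt\cN_\mu(b)$, see Lemma \ref{comp}.

The second stratification comes from the semi-infinite orbits $S^\la=U(\brF)t^\la K/K$. For $\la\in Y$ let $\la^\diamond\in Y_\RR$ be its $\s$-average and $\ul$ its image in $Y_\s=Y/(1-\s)Y$. Let $\conv(\la^\diamond)$ be the least dominant vector $\ge\la^\diamond$. We denote by $b(\la)$ the class with Kottwitz point $\kappa(t^\la)$ and Newton point $\conv(\la^\diamond)$. Its existence will also follow from \S\ref{sec-iso}. As in \cite{HV}, let $\ul(b)$ be the largest $\ul\in Y_\s$ with $\kappa(t^\la)=\kappa(b)$ and $\la^\diamond\le\nu(b)$. Thus
\begin{equation}\label{adjoint}
b(\la)\le[b]\iff\ul\le\ul(b).
\end{equation}
Let $\MV_\mu(\ul(b))$ be the set of irreducible components of the varieties $S^\la\cap\Gr_\mu$ with $\ul=\ul(b)$.

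Our first result identifies the two stratifications. We call a subset of $\cG_\mu$ admissible if it is stable under right multiplication by some congruence subgroup $K_m$.

\begin{thm}\label{main}
There are finite partitions $\cG_\mu=\sqcup_jA_j=\sqcup_jB_j$ into admissible locally closed subsets, and morphisms $k_j:A_j\to K$, such that $g\mapsto k_j(g)^{-1}g$ is an isomorphism $A_j\cong B_j$, and the resulting bijection $\Psi:\cG_\mu\to\cG_\mu$ satisfies
\[\Psi(\cN_\mu(b))=\bigsqcup_{\la\in Y,\ b(\la)=[b]}U(\brF)t^\la K\cap\cG_\mu\qquad\text{for all }[b]\in B(G).\]
\end{thm}

The Chen--Zhu conjecture is the top-dimensional part of this statement.

\begin{thm}\label{bij}
There is a bijection
\[\gamma:\JJ_b\backslash\Irrt X_\mu(b)\longrightarrow\MV_\mu(\ul(b))\]
such that $\Psi$ induces a birational map from $\cN_C$ to the preimage of $\gamma(C)$ in $\cG_\mu$. It does not depend on the choices made in the construction of $\Psi$.
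\end{thm}

The map $\Psi$ is only defined piecewise, so it says nothing about cohomology classes. Our second goal is to show that the two stratifications nevertheless agree in cohomology. Assume that $G$ is unramified. Let $\cS_\mu$ be the intersection complex of $\Gr_\mu$ with coefficients in $\Ql$, where $l\nmid q$. By geometric Satake \cite{MV}, \cite{Z}, the space $V_\mu=H^*(\Gr,\cS_\mu)$ is the irreducible $\widehat G$-module of highest weight $\mu$. We normalize this so that the weight space $V_\mu(\la)$ is spanned by the classes of the components of $S^\la\cap\Gr_\mu$. It lies in degree $-\<2\rho,\la\>$. Let $V_\mu(\ul(b))$ be the sum of the $V_\mu(\la)$ with $\ul=\ul(b)$.

Let $\Sht_K$ be the stack of local shtukas, that is, the quotient of the loop group $LG$ by $\s$-conjugation under $K$. The complex $\cS_\mu$ pulls back to it from $K\backslash LG/K$. We call $\cU\subseteq B(G)$ open if it is upward closed. It then defines an open substack $\Sht_{K,\cU}$ by \cite{RR}.

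\begin{thm}\label{filt}
Let $G$ be unramified. There is a canonical isomorphism $V_\mu\cong H^*(\Sht_K,\cS_\mu)$. For every open $\cU\subseteq B(G)$,
\[\ker\big(V_\mu\longrightarrow H^*(\Sht_{K,\cU},\cS_\mu)\big)=\bigoplus_{b(\la)\notin\cU}V_\mu(\la).\]
\end{thm}

In other words, a class is supported on the Newton strata $\le[b]$ if and only if it is supported on the union of the $S^\la$ with $\ul\le\ul(b)$. The lowest degree gives a linear form of the Chen--Zhu conjecture.

\begin{thm}\label{basis}
Let $G$ be unramified. The fundamental classes of the $\cN_C$, for $C\in\JJ_b\backslash\Irrt X_\mu(b)$, extend uniquely to classes with coefficients in $\cS_\mu$ and supports in the Newton strata $\le[b]$. Their images in $V_\mu$ form a basis of $V_\mu(\ul(b))$.
\end{thm}

\begin{rmk}
By the theory of weights, Theorem \ref{filt} determines the pure part of $H^*(\Sht_{K,\cU},\cS_\mu)$. We expect that there is nothing else, that is, that the restriction map is surjective. We do not prove this. We also do not compare $\gamma$ with the bijection of \cite{Nie}.
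\end{rmk}

\subsection{Strategy}
For Theorem \ref{main} we compose the isometry $(g\s)^{-1}$ of the Bruhat--Tits building with a slight contraction towards the vertex of $K$. The composite has a unique fixed point, and we call $g$ reduced if this point lies in a fixed Weyl chamber. Every element becomes reduced after $\s$-conjugation by $K$, and also after right multiplication by $K$, with the same ambiguity. The main point is that a reduced element of $U(\brF)t^\la K$ lies in $b(\la)$.

Contracting a nonexpansive map is a classical way to find its rate of escape \cite{KN}, and the description of Newton points by displacement is taken from \cite{CN}, \cite{HN2}. The construction is related to Meinrenken's tilings \cite{Me}. The theorem may be viewed as a loop group analogue of Spitzer's combinatorial lemma \cite{Sp}.

For Theorem \ref{filt} we pass to Iwahori level, where $\cS_\mu$ is replaced by a central sheaf filtered by Wakimoto sheaves $J_\la$. Partial Frobenius morphisms, used as in \cite{XZ} and \cite{Z2}, separate the graded pieces. This reduces the problem to a statement on Bernstein elements of the affine braid group, which we prove in \S\ref{sec-braid} by running the reduction method of He--Nie \cite{HN} in a varying Levi subgroup. One half of that statement is analogous to the vanishing of traces of Bernstein elements in \cite{Op}.

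\subsection{Comparison with earlier work}
The bijection of \cite{Nie} is built by reduction to superbasic and minuscule cases, and \cite{ZZ} uses twisted orbital integrals. We use neither of these theorems, and no case analysis. Theorem \ref{bij} covers ramified groups and all $b$. For such groups and quasi-split $\JJ_b$, components are also studied in \cite{vdH}. Other recent work relates Nie's map to $\JJ$-strata \cite{Sh}, or counts components at Iwahori level under regularity hypotheses \cite{Sa}. Cycle classes of strata of Shimura varieties, where $\mu$ is minuscule, are studied in \cite{WZ} and \cite{GH}, and those of components for unramified $b$ in \cite{XZ}. Theorems \ref{filt} and \ref{basis} hold for all $\mu$ and all $b$.

\section{Preliminaries}

\subsection{Root system}
Let $\tW=Y\rtimes W_0$ be the Iwahori--Weyl group of $G(\brF)$, and $\Phi$ the reduced root system of its affine Weyl group. We identify the apartment of $T$ in the extended building $\cB$ of $G(\brF)$ with $Y_\RR$, so that $K$ and $\s$ fix the origin $o$ and $t^\la$ translates by $\la$. Let $\D$ be the dominant alcove at $o$, and $I\subseteq K$ its Iwahori subgroup. Fix an inner product on $Y_\RR$ invariant under $W_0$ and $\s$.

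By \cite{Dr}, a dominant vector $\nu$ equals $\conv(v)$ if and only if $\nu-v$ is a nonnegative combination of simple coroots $\al^\vee$ with $\<\al,\nu\>=0$.

\subsection{The building}
The building is a complete CAT(0) space with metric $d$. Let $\vec d(x,y)$ be the dominant vector distance. It is $G(\brF)$-invariant, $\s$-equivariant and $1$-Lipschitz in each variable. Moreover $|\vec d|=d$ and $\vec d(x,z)\le\vec d(x,y)+\vec d(y,z)$, see \cite{CN}.

Let $\fc$ be the closed antidominant chamber. It is a strict fundamental domain for $K$ acting on $\cB$, and the projection $\pi:\cB\to\fc$ is $\pi(x)=-\vec d(x,o)$. If $N$ is the unipotent radical of a standard parabolic subgroup, a bounded subset of $N(\brF)$ fixes every $v\in Y_\RR$ on which all roots of $N$ are sufficiently negative.

\begin{lem}\label{fold}
(1) $|\pi(g^{-1}v)-v|\le d(o,go)$ for $g\in G(\brF)$ and $v\in\fc$.

(2) $\pi(nv)\le v$ for $n\in U(\brF)$ and $v\in Y_\RR$.
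\end{lem}
\begin{proof}
For (1), note that $\pi(g^{-1}v)=-\vec d(v,go)$ and $v=-\vec d(v,o)$. For (2), choose $p\in\fc$ fixed by $n$ such that $v-p$ is dominant. Then $-p=\vec d(p,o)\le\vec d(p,nv)+\vec d(nv,o)=v-p-\pi(nv)$.
\end{proof}

\subsection{Newton points}
For $w\in\tW$ some power $(w\s)^n$ acts on $Y_\RR$ as a translation, say by $n\nu_w$. The axis $A_w=\{v;\ w\s(v)=v+\nu_w\}$ is a nonempty affine subspace stable under $\RR\nu_w$. The Newton point of a lift $\dot w$ is the dominant conjugate of $\nu_w$, and every class in $B(G)$ contains such a lift \cite{He}. Hence
\begin{equation}\label{limit}
\nu(g)=\lim_{n\to\infty}\tfrac1n\,\vec d(x,(g\s)^nx)\qquad\text{for }g\in G(\brF),\ x\in\cB.
\end{equation}
We call $w$ \emph{tight} if $\bar\D\cap A_w$ has nonempty interior in $A_w$.

\begin{lem}\label{mazur}
(1) $\nu(g)\le\vec d(x,g\s x)^\diamond$ and $|\nu(g)|\le d(x,g\s x)$ for all $x\in\cB$.

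(2) If $w$ is tight, then $IwI\subseteq[\dot w]$.
\end{lem}
\begin{proof}
Part (1) follows from \eqref{limit} and the triangle inequality. For (2) we may assume $g=i\dot w$ with $i\in I$. Let $p$ be an interior point of $\bar\D\cap A_w$. Then $g\s$ maps $[p-\nu_w,p]$ to $i[p,p+\nu_w]$, which agrees with $[p,p+\nu_w]$ near $p$. So the translates of this segment under $g\s$ form a local geodesic, hence a geodesic. By \eqref{limit} we get $\nu(g)=\nu(\dot w)$, and clearly $\kappa(g)=\kappa(\dot w)$.
\end{proof}

Only finitely many classes $[b]$ meet $\cG_\mu$. Each $X_\mu(b)$ is covered by the $\JJ_b$-translates of a bounded set, by \cite{RZ}, \cite{HV2}. So every element of $\cN_\mu(b)$ is $\s$-conjugate to $b$ by an element of a fixed bounded set. Therefore there is a constant $c_\mu$ such that
\begin{equation}\label{bounded}
\text{each $g\in\cG_\mu$ admits $y\in\cB$ with $d(o,y)\le c_\mu$ and $d(y,g\s y)=|\nu(g)|$.}
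\end{equation}

\subsection{Components of Newton strata}
The following is known.

\begin{lem}\label{comp}
The map $C\mapsto\cN_C$ induces a bijection from $\JJ_b\backslash\Irrt X_\mu(b)$ to $\Irrt\cN_\mu(b)$. If $\cN_\mu(b)$ is nonempty, its codimension in $\cG_\mu$ is $\<\rho,\mu-\ul(b)\>$.
\end{lem}
\begin{proof}
The Deligne--Lusztig reduction (\cite{He}, \cite[\S\S2--3]{HNY}) divides $\cN_\mu(b)$ into finitely many admissible locally closed subsets $\cN_p$, indexed by reduction paths $p$ that end in minimal length elements $w_p$ with $Iw_pI\subseteq[b]$. Modulo $\s$-conjugation by $I$, the set $\cN_p$ is an iterated $\mathbb A^1$- and $\mathbb G_m$-bundle over $Iw_pI$. In particular it is irreducible. The variety $X_p=\{hI;\ h^{-1}b\s(h)\in\cN_p\}$ is the corresponding bundle over $X_{w_p}(b)$.

By \cite[Theorem 4.8]{He}, $X_{w_p}(b)$ has dimension $\ell(w_p)-\<2\rho,\nu(b)\>$ and $\JJ_b$ permutes its components transitively. Since $\sqcup_pX_p$ is a $K/I$-bundle over $X_\mu(b)$, we obtain the bijection, and the codimension is $\<2\rho,\mu-\nu(b)\>-\dim X_\mu(b)$. Finally, the dimension formula can be written as $\dim X_\mu(b)=\<\rho,\mu+\ul(b)-2\nu(b)\>$, see \cite{He2}, \cite{HV}, \cite{ZZ}.
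\end{proof}

We also recall that $S^\la\cap\Gr_\mu$ is empty or equidimensional of dimension $\<\rho,\mu+\la\>$. See \cite{MV}, \cite{Z}, and for ramified groups \cite{ALRR}, \cite{AGLR}. In particular, all its components meet $\cG_\mu/K$.

\section{Proof of Theorems \ref{main} and \ref{bij}}\label{sec-iso}

\subsection{Reduced elements}
Fix $\mu\in Y^+$ and $0<\tau<1$. Put $\ep=1-\tau$ and $r=|\mu|$. For $u\in\fc$ define
\[\Sigma_u=\{g\in\cG_\mu;\ g\s(u)=\tau u\}.\]
The elements of these sets are called \emph{reduced}. The stabilizer $K_u$ of $u$ in $K$ is connected and fixes $\tau u$.

If $g\in\Sigma_u$, then $\s u=\pi(g^{-1}\tau u)$. By Lemma \ref{fold} (1) we have $|\s u-\tau u|\le r$, and hence
\begin{equation}\label{size}
\ep|u|\le r.
\end{equation}
Moreover $w\s(u)=\tau u$ for some $w\in\tW$. This equation determines $u$, and $w$ lies in a finite set by \eqref{size}. So only finitely many $\Sigma_u$ are nonempty. Each is closed and admissible.

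\begin{lem}\label{two}
Let $g\in\cG_\mu$.

(1) There is a unique pair $(u,sK_u)$, with $u\in\fc$ and $s\in K$, such that $s^{-1}g\s(s)\in\Sigma_u$.

(2) There is a unique such pair for which $g\s(s)\in\Sigma_u$.
\end{lem}
\begin{proof}
Let $h_\tau(x)$ be the point of $[o,x]$ at distance $\tau d(o,x)$ from $o$. The map $h_\tau:\cB\to\cB$ commutes with $K$, and it is $\tau$-Lipschitz by the CAT(0) inequality. Pairs $(u,sK_u)$ correspond bijectively to points $x=su$ of $\cB$. The conditions in (1) and (2) say respectively that
\[x=(g\s)^{-1}h_\tau(x)\qquad\text{and}\qquad x=(g\s)^{-1}h_\tau(\pi(x)).\]
In both cases the right side is a $\tau$-Lipschitz function of $x$. So there is a unique solution.
\end{proof}

\subsection{The Newton point of a reduced element}

\begin{prop}\label{key}
There is $\tau_0<1$, depending only on $G$ and $\mu$, such that the following holds for $\tau_0<\tau<1$. If $g\in\Sigma_u\cap U(\brF)t^\la K$, then $[g]=b(\la)$. Moreover, this class depends only on $u$.
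\end{prop}
\begin{proof}
Put $\nu=\nu(g)$. The pair $(\nu,\la)$ lies in a finite set independent of $\tau$. The vector $a=-\ep u$ is dominant, $\vec d(u,g\s u)=a$, and $|a|\le r$. We first claim that
\[\tag{a}|a-\nu|^2\le4rc_\mu\ep.\]
Take $y$ as in \eqref{bounded}. By convexity of the metric,
\[d(u,y)\le|\nu|+d(u,(g\s)^{-1}y)=|\nu|+d(\tau u,y)\le|\nu|+\tau d(u,y)+\ep c_\mu.\]
Hence $|a|=\ep|u|\le|\nu|+2\ep c_\mu$. On the other hand, $\nu\le a^\diamond$ and $|\nu|\le|a|$ by Lemma \ref{mazur}. As $\nu$ is dominant and $\s$-invariant, we get $(\nu,a)\ge|\nu|^2$. So $|a-\nu|^2\le|a|^2-|\nu|^2\le4rc_\mu\ep$, which is (a). In particular, for small $\ep$ the point $u$ determines $\nu$.

Next, Lemma \ref{fold} (2) gives $\s u=\pi(g^{-1}\tau u)\le\tau u-\la$. Taking $\s$-averages,
\[\tag{b}\la^\diamond\le a^\diamond.\]

Let $MN$ be the standard parabolic subgroup whose Levi factor $M$ is the centralizer of $\nu$. We claim that for small $\ep$,
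\[\tag{c}a^\diamond-\la^\diamond\in\RR\Phi_M^\vee.\]
Write $g=nmk$, where $k\in K$ and where $n\in N(\brF)$, $m\in M(\brF)$ lie in bounded sets depending only on $\mu$. For each root $\al$ of $N$, the number $\<\al,\tau u\>=-\tau\ep^{-1}\<\al,a\>$ tends to $-\infty$ as $\ep\to0$, uniformly in $g$, by (a). So for small $\ep$ the element $n$ fixes $\tau u$, and $\s u=\pi(m^{-1}\tau u)$.

The point $m^{-1}\tau u$ lies in the building of $M$. It is therefore conjugate under $K\cap M(\brF)$ to an $M$-antidominant $z\in Y_\RR$, and $z\equiv\tau u-\la$ modulo $\RR\Phi_M^\vee$. By Lemma \ref{fold} (1) for $M$, the distance $|z-\tau u|$ is bounded. Thus $z\in\fc$ for small $\ep$, that is, $z=\s u$. Taking $\s$-averages gives (c).

By (b) and (c), $a^\diamond-\la^\diamond$ lies in the closed cone spanned by the simple coroots of $M$. By (a), the vector $\nu-\la^\diamond$ is at distance $O(\sqrt\ep)$ from this cone. Since it takes only finitely many values, it lies in the cone once $\ep$ is small. Hence $\nu=\conv(\la^\diamond)$. As $\kappa(g)=\kappa(t^\la)$, we conclude that $[g]=b(\la)$.
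\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $\tau\in(\tau_0,1)$. For each $u$ with $\Sigma_u\ne\emptyset$, the variety $K/K_u$ is a finite union of $I$-orbits. Over each orbit the map $K\to K/K_u$ has a section, built from affine root subgroups. Let $(u_j,O_j,s_j)$ run over these points, orbits and sections. Put $E=\sqcup_jO_j\times\Sigma_{u_j}$, and define $\varphi,\psi:E\to\cG_\mu$ by
\[\varphi(z,g)=s_j(z)\,g\,\s(s_j(z))^{-1},\qquad\psi(z,g)=g\,\s(s_j(z))^{-1}.\]
Both maps are bijective by Lemma \ref{two}. For large $m$ they descend to bijective morphisms $E/K_m\to\cG_\mu/K_m$ of perfect varieties. Such a morphism is an isomorphism over a dense open subset. By noetherian induction, $E$ has a finite admissible partition on whose members both $\varphi$ and $\psi$ are immersions.

Thus $\Psi=\psi\circ\varphi^{-1}$ has the required form. By Proposition \ref{key}, if $\psi(z,g)\in U(\brF)t^\la K$, then $[\varphi(z,g)]=[g]=b(\la)$. This proves the theorem.\qed

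\subsection{Proof of Theorem \ref{bij}}
By Theorem \ref{main} applied to all $\mu$, we have $[b]=b(\la')$ for some $\la'$. If $\ul=\ul(b)$, then $\ul'\le\ul$ and so $[b]\le b(\la)\le[b]$ by \eqref{adjoint}. Hence all such $\la$ occur in the union of Theorem \ref{main}. Every other $\la$ occurring there has $\<\rho,\la\><\<\rho,\ul(b)\>$.

The set $U(\brF)t^\la K\cap\cG_\mu$ is empty or of pure codimension $\<\rho,\mu-\la\>$. So the components of $\Psi(\cN_\mu(b))$ of codimension $\<\rho,\mu-\ul(b)\>$ correspond to the members of $\MV_\mu(\ul(b))$. A piecewise isomorphism matches top-dimensional components birationally. With Lemma \ref{comp} this gives $\gamma$.

It remains to prove independence of the choices. Let $g$ be a geometric generic point of $\cN_C$, and work with the building over its field of definition. Let $x_\tau$ be the fixed point in Lemma \ref{two} (1), let $u=\pi(x_\tau)$, and let $S_\tau\subseteq\cG_\mu$ be the closure of $\Psi(g)$. By Proposition \ref{key} we have $\Sigma_uK\subseteq\Psi(\cN_\mu(b))$. So $S_\tau$ is a component of the closure of $\Sigma_uK$, and is stable under left multiplication by the connected group $K_u$. Hence
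\[\tag{a}s^{-1}g\in S_\tau\quad\text{for every $s\in K$ with }x_\tau\in s\fc.\]
For any other choice of sections the generic point of the new component is of this form. So $S_\tau$ does not depend on the sections.

The point $x_\tau$ depends continuously on $\tau$. So for $\tau'$ near $\tau$ it lies in the closure of the facet of $x_{\tau'}$, and $x_{\tau'}\in s\fc$ implies $x_\tau\in s\fc$. By (a) the generic point of $S_{\tau'}$ lies in $S_\tau$, whence $S_{\tau'}=S_\tau$. Thus $S_\tau$ is constant on $(\tau_0,1)$.\qed

\section{The Bernstein elements}\label{sec-braid}
From now on $G$ is unramified.

\subsection{Signed galleries}
Let $\fB$ be the braid group of $\tW$. It has generators $T_w$, with $T_wT_{w'}=T_{ww'}$ when the lengths add. A \emph{band} is a conjugate of $T_s$ for a simple affine reflection $s$. Write $\beta\preceq\beta'$ if $\beta^{-1}\beta'$ is a product of bands. This relation is invariant under left and right multiplication.

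For $y,y'\in\tW$, a gallery from $y$ to $y'$ is a word $y^{-1}y'=s_1\cdots s_k\omega$ with $\ell(\omega)=0$. It passes through the alcoves $ys_1\cdots s_i\D$. If each crossing is given a sign $e_i=\pm1$, the gallery defines the braid $T_{s_1}^{e_1}\cdots T_{s_k}^{e_k}T_\omega$. Changing a sign from $-1$ to $+1$ increases this braid with respect to $\preceq$.

Let $L$ be a $\s$-stable standard Levi subgroup, with Iwahori--Weyl group $\tW_L$ and base alcove $\D_L\supseteq\D$. A signed gallery is \emph{oriented outside $L$} if a crossing of a wall that is not a wall of $L$ has sign $+1$ exactly when the corresponding positive root increases. This property is preserved when the gallery is moved by $\tW_L$.

Let $\beta_L(y,y')$ be the braid of a gallery from $y$ to $y'$ that is oriented outside $L$, and in which a crossing of a wall of $L$ has sign $+1$ exactly when it leads away from $\D$. It equals $T_{t^\eta y}^{-1}T_{t^\eta y'}$, where $\eta$ is central in $L$ and very positive on the other positive roots. So it is independent of the gallery, and $\beta_L(y,y')\beta_L(y',y'')=\beta_L(y,y'')$.

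Put $T^L_w=\beta_L(1,w)$. For $w,w'\in\tW_L$ whose lengths in $\tW_L$ add, we have $\beta_L(w,ww')=T^L_{w'}$, and hence $T^L_{ww'}=T^L_wT^L_{w'}$. The Bernstein elements are $\theta_\la=T^T_{t^\la}$. They are multiplicative in $\la$, and $\theta_\la=T_{t^\la}$ for dominant $\la$.

\begin{lem}\label{levi}
(1) If $s$ is a simple reflection of $\tW_L$, then $T^L_s$ is a band.

(2) Let $w\in\tW_L$ and $y\D\subseteq\D_L$. Consider a signed minimal gallery from $y$ to $w\s(y)$ that is oriented outside $L$, with signs $e_1,\dots,e_k$ at the walls of $L$. Its braid is $\s$-conjugate to $(T^L_{s_1})^{e_1}\cdots(T^L_{s_k})^{e_k}T^L_\omega$, for a reduced expression $w=s_1\cdots s_k\omega$ in $\tW_L$.
\end{lem}
\begin{proof}
Let $z\in\tW_L$ and $y_1\D,y_2\D\subseteq\D_L$. A gallery from $zy_1$ to $zy_2$ inside $z\D_L$ that is oriented outside $L$ has braid $(T^L_{y_1})^{-1}T^L_{y_2}$. If $y_1\D$ has a face on the wall of $s$, it follows that
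\[T^L_s=T^L_{y_1}\,T_{y_1^{-1}sy_1}\,(T^L_{y_1})^{-1}.\]
This proves (1). For (2), cut the gallery at the walls of $L$ and apply these two formulas. The product telescopes to $(T^L_y)^{-1}(T^L_{s_1})^{e_1}\cdots(T^L_{s_k})^{e_k}T^L_\omega\,\s(T^L_y)$.
\end{proof}

\subsection{Full and null braids}
Fix an open $\cU\subseteq B(G)$, viewed also as a subset of $G(\brF)$. Suppose we are given two subsets of $\fB$, both stable under $\s$-conjugation, whose elements are called \emph{full} and \emph{null}, such that:

\begin{itemize}
\item[(P1)] $T_w$ is full if $IwI\subseteq\cU$, and null if $IwI\cap\cU=\emptyset$;
\item[(P2)] if $c$ is a band and $\beta$, $\beta c$ are full, then $\beta c^2$ and $\beta c^{-1}$ are full;
\item[(P3)] if $\beta\preceq\beta'$ and $\beta'$ is null, then $\beta$ is null.
\end{itemize}

\begin{prop}\label{dich}
The braid $\theta_\la$ is full if $b(\la)\in\cU$, and null if $b(\la)\notin\cU$.
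\end{prop}

\subsection{The case $b(\la)\notin\cU$}
We first show the following.

(a) \emph{If $\al$ is a simple root and $\al<0$ on $y\D$, then $\beta_T(y,s_\al y)\succeq1$.}

Take a minimal gallery from $y$ to some $y'$ such that $y'\D$ is on the same side of the wall $\al=0$ and has a face on it. This gallery crosses walls parallel to $\al=0$ only with sign $+1$. Reflecting it by $s_\al$ reverses these signs and preserves all others. So $\beta_T(s_\al y,s_\al y')\preceq\beta_T(y,y')$. Now (a) follows from
\[\beta_T(y,s_\al y)=\beta_T(y,y')\,T_{y'^{-1}s_\al y'}\,\beta_T(s_\al y,s_\al y')^{-1}.\]

Let $\nu=\conv(\la^\diamond)$. Write $\nu-\la^\diamond=\sum_{i=1}^km_i(\al_i^\vee)^\diamond$, where $m_i>0$ and the $\al_i$ are simple roots in distinct $\s$-orbits. Then there is $u\in Y_\RR$ such that the points
\[u_i=\la+\s u+\sum_{j\le i}m_j\al_j^\vee\qquad(0\le i\le k)\]
satisfy $u_k=u+\nu$. The $\al_i$ are linearly independent on $Y_\RR^\s$. Adding a $\s$-invariant vector to $u$, we may therefore assume $\<\al_i,u_{i-1}\>=-m_i$ for all $i$. Then $u_i=s_{\al_i}u_{i-1}$.

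Choose $y$ with $u\in y\bar\D$. Put $y_0=t^\la\s(y)$ and $y_i=s_{\al_i}y_{i-1}$, so that $u_i\in y_i\bar\D$. By Lemma \ref{levi} (2), $\theta_\la$ is $\s$-conjugate to $\beta_T(y,y_0)$. By (a),
\[\beta_T(y,y_0)\preceq\beta_T(y,y_k)\preceq T_w,\qquad\text{where }w=y^{-1}y_k.\]
The point $p=y^{-1}u$ lies in $\bar\D$, and $w\s(p)=y^{-1}(u+\nu)$. So $\vec d(p,g\s p)=\nu$ for every $g\in IwI$, and $[g]\le b(\la)$ by Lemma \ref{mazur}. Thus $IwI\cap\cU=\emptyset$, and $\theta_\la$ is null by (P1) and (P3).

\subsection{The case $b(\la)\in\cU$}

\begin{lem}\label{reduce}
Let $w=s_1\cdots s_k\omega$ be a reduced expression in $\tW_L$. Suppose that $T^L_x$ is full for every $x\in\tW_L$ that is tight for $L$ and whose class in $B(L)$ meets the closure of $I_LwI_L$, where $I_L=I\cap L(\brF)$. Then $(T^L_{s_1})^{e_1}\cdots(T^L_{s_k})^{e_k}T^L_\omega$ is full for all signs $e_i$.
\end{lem}
\begin{proof}
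Since bands are stable under conjugation, (P2) applies at any position in a word. Using it to remove inverses and then squares, we are reduced to the braids $T^L_x$ with $x\le w$ in $\tW_L$. We prove, by induction on the length, that $T^L_x$ is full whenever all classes meeting $I_LxI_L$ meet the closure of $I_LwI_L$.

By He--Nie \cite[\S2]{HN}, $x$ can be moved to a tight element by steps $x\mapsto sx\s(s)$ that do not increase the length. A step preserving the length changes neither the $\s$-conjugacy class of $T^L_x$ nor the set of classes meeting $I_LxI_L$. If $x'=sx\s(s)$ is shorter than $x$, then $T^L_x$ is $\s$-conjugate to $T^L_{x'}(T^L_{\s(s)})^2$. By (P2) it suffices to treat $x'$ and $sx$. Every class meeting $I_Lx'I_L$ or $I_LsxI_L$ meets $I_LxI_L$, so the induction hypothesis applies.
\end{proof}

Consider pairs $(L,w)$ such that $w\in\tW_L$ is tight for $L$, $\kappa(\dot w)=\kappa(t^\la)$, and the $L$-dominant conjugate $\nu$ of $\nu_w$ satisfies $\nu\ge\la^\diamond$. The pair $(T,t^\la)$ is one of them. We show that $T^L_w$ is full for all such pairs. The vectors $\nu_w$ for $w\in\tW$ lie in a lattice, and we argue by induction on the number of lattice points $\nu'>\nu$ with $|\nu'|\le|\nu|$.

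Choose $u\in A_w\cap\bar\D_L$ such that every wall through $u$ contains $A_w$. Choose $y$ with $u\in y\bar\D$ and $y\D\subseteq\D_L$. By Lemma \ref{levi}, $T^L_w$ is $\s$-conjugate to the braid $\beta$ of a minimal gallery from $y$ to $w\s(y)$ that is oriented outside $L$ and has sign $+1$ at the walls of $L$.

Move this gallery by an element $z\in W_L$ with $z\nu_w=\nu$. It now runs from $zy$ to $x\s(zy)$, where $x=zw\s(z)^{-1}$. Let $L_\nu$ be the centralizer of $\nu$ in $L$. The linear part of $x\s$ fixes the $L$-dominant vector $\nu$, so $\s\nu=\nu$ and $x\in\tW_{L_\nu}$. The closures of the first and last alcoves contain $zu$ and $zu+\nu$. Hence each wall not parallel to $\nu$ can only be crossed in the direction of $\nu$. As $\nu$ is $L$-dominant, the gallery is oriented outside $L_\nu$.

Let $L'\supseteq L_\nu$ be the standard Levi subgroup whose simple roots are those $\al$ with $\<\al,\nu\>\le0$. It is $\s$-stable.

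Case (1): $L'=L_\nu$. Then $\nu$ is dominant and all signs are $+1$. So $\beta=T_{w'}$, where $w'=y^{-1}w\s(y)$ is tight for $G$ by the choice of $u$. Its Newton point is $\nu\ge\la^\diamond$, so $[\dot w']\ge b(\la)$. By Lemma \ref{mazur} (2) and (P1), $\beta$ is full.

Case (2): $L'\ne L_\nu$. Move the gallery by $\tW_{L'}$ so that it starts in $\D_{L'}$. This replaces $x$ by a $\s$-conjugate $x'\in\tW_{L'}$ such that $|x'\s(p)-p|=|\nu|$ for some $p\in\bar\D_{L'}$. By Lemmas \ref{levi} and \ref{reduce}, it suffices to treat the pairs $(L',w')$ for which $w'$ is tight and its class meets the closure of $I_{L'}x'I_{L'}$.

Let $\nu'$ be the $L'$-dominant Newton point of such a $w'$. Every $g$ in that closure satisfies $d(p,g\s p)\le|\nu|$, so $|\nu'|\le|\nu|$. Moreover, $\nu'-\nu$ lies in $\RR\Phi_{L'}^\vee$, and it is $L'$-dominant because $\nu$ is $L'$-antidominant. Hence $\nu'\ge\nu$. If $\nu'>\nu$, the induction hypothesis applies. If $\nu'=\nu$, then $\nu$ is central in $L'$ and $(L',w')$ falls under Case (1). This completes the proof of Proposition \ref{dich}.\qed

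\section{Proof of Theorems \ref{filt} and \ref{basis}}

\subsection{The functors $\bH_\cU$}
Let $\Fl=LG/I$ and $\Hk=I\backslash LG/I$. Let $\cH$ be the category of constructible $\Ql$-complexes on $\Hk$ with bounded support, with convolution $\star$ and unit $\delta$. We ignore Tate twists. The costandard perverse sheaves $j_{w*}$ are invertible, and $T_w\mapsto j_{w*}$ assigns to each $\beta\in\fB$ an invertible object $\cF_\beta$, up to isomorphism. The objects $J_\la=\cF_{\theta_\la}$ are the Wakimoto sheaves. They come with associative isomorphisms $J_\la\star J_\eta\cong J_{\la+\eta}$, which are the obvious ones for dominant $\la$ and $\eta$.

Let $\Sht_I$ be the quotient of $LG$ by $\s$-conjugation under $I$. For $\cU\subseteq B(G)$ open and $\cF\in\cH$ put
\[\bH_\cU(\cF)=H^*(\Sht_{I,\cU},\cF),\qquad\bH(\cF)=H^*(\Sht_I,\cF),\]
where $\cF$ is pulled back along the pro-smooth map $\Sht_I\to\Hk$. These groups can be computed at finite level, as in \cite[\S5]{XZ}.

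By proper base change, $\bH_\cU(\cF\star\cF')$ is the cohomology of $\cF\boxtimes\cF'$ on the stack of pairs $(g_1,g_2)$ with $g_1g_2\in\cU$, modulo $(g_1,g_2)\sim(ig_1j^{-1},jg_2\s(i)^{-1})$ for $i,j\in I$. The partial Frobenius $(g_1,g_2)\mapsto(g_2,\s(g_1))$ is an automorphism of this perfect stack. It gives the \emph{rotation}
\begin{equation}\label{rot}
\bH_\cU(\cF\star\cF')\cong\bH_\cU(\cF'\star\s_*\cF).
\end{equation}
This is an isomorphism of cohomological functors in each variable, compatible with restriction in $\cU$. Rotating two factors one after the other is the same as rotating their product. For $\cF'=\delta$ the rotation is induced by $\s$.

Let $R=H^*(BT)$, with augmentation ideal $R_+$. Each $\chi\in R$ gives two classes $\chi',\chi''$ on $\Hk$, from the left and from the right. So $\HH(\cF)=H^*(\Hk,\cF)$ is an $R$-bimodule. The map $\Sht_I\to\Hk$ is a base change of the graph of Frobenius $BI\to BI\times BI$. Up to pro-unipotent fibres it is a $T$-torsor, with Chern classes $\chi''-(\s^*\chi)'$ for $\chi\in H^2(BT)$. Here $\s^*$ acts on $H^2(BT)$ as $q$ times an automorphism of finite order. The Gysin sequence shows that
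\begin{equation}\label{gysin}
\bH(\cF)=\HH(\cF)/(\chi''-(\s^*\chi)')
\end{equation}
whenever these classes, for $\chi$ in a basis of $H^2(BT)$, form a regular sequence on $\HH(\cF)$.

\begin{lem}\label{line}
Let $\deg:\fB\to\mathbb Z$ be the homomorphism with $\deg T_w=\ell(w)$. Then $\bH(\cF_\beta)=H^*(\Fl,\cF_\beta)$ is one-dimensional and lies in degree $-\deg\beta$. Both actions of $R_+$ on $\bH_\cU(\cF_\beta)$ are zero.
\end{lem}
\begin{proof}
Convolution with $j_{w*}$ shifts $H^*(\Fl,-)$ by $\ell(w)$. So $H^*(\Fl,\cF_\beta)$ is a line in degree $-\deg\beta$, and $\HH(\cF_\beta)$ is free of rank one over $R$. Let $z$ be the image of $\beta$ in $W_0$. Then $\chi''=(z\chi)'$ as morphisms $\cF_\beta\to\cF_\beta[2]$, because this holds for standard and costandard objects. Since $z-\s^*$ is invertible on $H^2(BT)$, both assertions follow.
\end{proof}

\begin{prop}\label{wak}
The restriction $\bH(J_\la)\to\bH_\cU(J_\la)$ is an isomorphism if $b(\la)\in\cU$, and zero otherwise.
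\end{prop}
\begin{proof}
Call $\beta$ full (resp.\ null) if $\bH(\cF_\beta)\to\bH_\cU(\cF_\beta)$ is an isomorphism (resp.\ zero). By \eqref{rot} both notions are stable under $\s$-conjugation. By Proposition \ref{dich} it suffices to check (P1)--(P3).

Property (P1) holds because $\bH_\cU(j_{w*})$ is, up to shift, the cohomology of $IwI\cap\cU$ modulo $I$. Property (P2) holds because $\cF_{c^2}$ and $\cF_{c^{-1}}$ lie in the triangulated category generated by $\delta$ and $\cF_c$.

For (P3) we may assume, after $\s$-conjugation, that $\beta'=\beta T_s$. Let $\cE_s$ be the constant sheaf on $I\sqcup IsI$. There are distinguished triangles
\[j_{s!}[-1]\to\cE_s\to\delta,\qquad\delta[-2]\to\cE_s\to j_{s*}[-1].\]
Convolve them on the left with $\cF_\beta$. By Lemma \ref{line}, $\bH(\cF_\beta\star j_{s!}[-1])$ lies in degree $2-\deg\beta$. So a generator $v$ of $\bH(\cF_\beta)$ lifts to $\tilde v\in\bH(\cF_\beta\star\cE_s)$. As $\beta T_s$ is null, $\tilde v|_\cU$ comes from a class $v'\in\bH_\cU(\cF_\beta[-2])$. Then $v|_\cU$ is the image of $v'$ under the composite $\delta[-2]\to\cE_s\to\delta$, which is an element of $R_+$. So $v|_\cU=0$ by Lemma \ref{line}.
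\end{proof}

\subsection{Central sheaves}
We use the following properties of the central sheaf attached to $V_\mu$. They are due to Gaitsgory \cite{Ga} and Arkhipov--Bezrukavnikov \cite[\S3]{AB} in equal characteristic (see also \cite{AR}), and to Ansch\"utz--Louren\c co--Wu--Yu \cite{ALWY} in mixed characteristic.

\begin{thm}\label{central}
There is a perverse sheaf $Z\in\cH$, defined over a finite field, with the following properties.

(1) Its pushforward along $\Fl\to\Gr$ is $\cS_\mu$.

(2) It has a filtration by perverse subsheaves $Z_{\le h}$ with
\[\gr_hZ=\bigoplus_{\<2\rho,\la\>=h}V_\mu(\la)\otimes J_\la,\]
which induces the weight decomposition of $H^*(\Fl,Z)=V_\mu$. Filtrations of this kind, and the decompositions of their graded pieces, are preserved by isomorphisms.

(3) For $\eta\in Y$ there is an isomorphism $Z\star J_\eta\cong J_\eta\star Z$. On each summand of $\gr Z$ it is, up to sign, induced by $J_\la\star J_\eta\cong J_{\la+\eta}\cong J_\eta\star J_\la$.
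\end{thm}

\begin{lem}\label{level}
There are canonical isomorphisms $H^*(\Sht_K,\cS_\mu)\cong V_\mu\cong\bH(Z)$. A class vanishes in $H^*(\Sht_{K,\cU},\cS_\mu)$ if and only if it vanishes in $\bH_\cU(Z)$.
\end{lem}
\begin{proof}
By Theorem \ref{central} (2) and parity, $\HH(Z)$ is a free left $R$-module on which $\chi'-\chi''$ is nilpotent. By the localization theorem this operator is diagonalizable over the fraction field of $R$. So $\chi'=\chi''$ on $\HH(Z)$, and \eqref{gysin} gives $\bH(Z)=\HH(Z)/R_+=V_\mu$.

Let $R_0=R^{W_0}$ and $E=H^*(K\backslash LG/K,\cS_\mu)$. Then $\HH(Z)=R\otimes_{R_0}E$. Hence the two actions of $R_0$ on $E$ agree, and $E$ is free over $R_0$ with fibre $V_\mu$. Let $\cE$ be the constant sheaf on $K$. Then $Z\star\cE$ is the pullback of $\cS_\mu$ to $\Hk$, and
\[\HH(Z\star\cE)=R\otimes_{R_0}E\otimes_{R_0}R\]
is free over the Cohen--Macaulay ring $R\otimes_{R_0}R$. The quotient of this ring by the classes $\chi''-(\s^*\chi)'$ is $H^*(K/I)$, so they form a regular sequence. Thus $\bH(Z\star\cE)=V_\mu\otimes H^*(K/I)$.

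On the other hand, $f:\Sht_I\to\Sht_K$ is a $K/I$-bundle, so that $\bH(Z\star\cE)=R\otimes_{R_0}H^*(\Sht_K,\cS_\mu)$. By faithful flatness, the pullback $E\to H^*(\Sht_K,\cS_\mu)$ induces an isomorphism $V_\mu\cong H^*(\Sht_K,\cS_\mu)$.

The restriction $\cE\to\delta$ and the Gysin map $\delta\to\cE[2\dim K/I]$, combined with $f^*$ and $f_*$, give maps
\[H^*(\Sht_{K,\cU},\cS_\mu)\longrightarrow\bH_\cU(Z)\longrightarrow H^*(\Sht_{K,\cU},\cS_\mu)\]
compatible with restriction in $\cU$. Take $\cU=B(G)$. The first map is the identity of $V_\mu$. The composite $\cE\to\cE[2\dim K/I]$ is the class of the diagonal of $K/I$ in $R\otimes_{R_0}R$. Since $\chi'=\chi''$ on $\HH(Z)$, it acts on $V_\mu\otimes H^*(K/I)$ through its restriction to the graph of Frobenius. This is a nonzero multiple of the class of a point. So the composite of the two maps is a nonzero scalar, and the last assertion follows.
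\end{proof}

\subsection{Separation of the graded pieces}
By a piece of $Z$ we mean a subquotient $Z_{\le h'}/Z_{\le h}$.

\begin{lem}\label{operator}
For each weight $\la$ of $V_\mu$ there are endomorphisms $D_\la$ of $\bH_\cU(Z')$, for all open $\cU$ and all pieces $Z'$, such that:

(1) they commute with restriction in $\cU$ and with the long exact sequences of the filtration, and preserve the summands of $\bH_\cU(\gr_hZ)$;

(2) $D_\la$ vanishes on $V_\mu(\la)\otimes\bH_\cU(J_\la)$;

(3) $D_\la$ is a nonzero scalar on $V_\mu(\la')\otimes\bH(J_{\la'})$ if $\<\rho,\la'\>\ne\<\rho,\la\>$.
\end{lem}
\begin{proof}
Choose $n$ such that $\s^n$ is trivial on $Y$, and such that $Z$ and the Mirkovi\'c--Vilonen cycles in $\Gr_\mu$ are defined over $\mathbb F_{q^n}$. Then $\s^n_*$ defines an operator $\phi$ on the groups $\bH_\cU(Z')$. After rescaling, it acts on $V_\mu(\la')\subseteq\bH(Z)$ by $q^{n\<\rho,\mu+\la'\>}$, since this space is spanned by cycles of dimension $\<\rho,\mu+\la'\>$.

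For $\eta\in Y^\s$, the rotation of $J_\eta$ and Theorem \ref{central} (3) define an operator
\[\Theta_\eta:\bH_\cU(Z')=\bH_\cU(J_\eta\star J_{-\eta}\star Z')\cong\bH_\cU(J_{-\eta}\star Z'\star J_\eta)\cong\bH_\cU(Z').\]
By Theorem \ref{central} (2), both $\phi$ and $\Theta_\eta$ satisfy (1).

For arbitrary $\eta\in Y$, let $\rot_\eta:\bH_\cU(J_{\la'})\to\bH_\cU(J_{\la'-\eta+\s\eta})$ be the rotation of the first factor of $J_\eta\star J_{\la'-\eta}$. For $\eta\in Y^\s$, the operator $\Theta_\eta$ acts on $V_\mu(\la')\otimes\bH_\cU(J_{\la'})$ as $\pm1\otimes\rot_\eta$. We claim:

(a) \emph{Up to sign, the scalar by which $\rot_\eta$ acts on $\bH(J_{\la'})$, for $\eta\in Y^\s$, is independent of $\la'$.}

Let $e_\xi$ generate $\HH(J_\xi)$. The products $e_\xi\cup e_{\xi'}$ and $e_{\xi'}\cup e_\xi$ both generate $\HH(J_{\xi+\xi'})$. Their ratio is bimultiplicative in $(\xi,\xi')$ by associativity. It is $\pm1$ for dominant $\xi,\xi'$, and hence always. Now the rotation sends $e_\eta\cup e_{\la'-\eta}$ to $\pm e_{\la'-\eta}\cup\s_*e_\eta$. So the scalar is, up to sign, the eigenvalue of $\s_*$ on $e_\eta$. This proves (a).

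Take $\eta=\la+\s\la+\cdots+\s^{n-1}\la$. Up to nonzero scalars independent of $\cU$, the action of $\s^n_*$ on $\bH_\cU(J_\la)$ is
\[\rot_{\s^{n-1}\la}\circ\cdots\circ\rot_\la=\rot_\eta.\]
So $\phi$ acts on $V_\mu(\la)\otimes\bH_\cU(J_\la)$ as $\phi_\la\otimes\rot_\eta$, where $\phi_\la$ is an automorphism of $V_\mu(\la)$ independent of $\cU$. The case $\cU=B(G)$ shows that $\phi_\la$ is a scalar. Hence there is a constant $c$ such that $D_\la=\phi-c\,\Theta_\eta$ satisfies (2). By (a), it acts on $V_\mu(\la')\otimes\bH(J_{\la'})$ by $q^{n\<\rho,\mu+\la'\>}\pm q^{n\<\rho,\mu+\la\>}$. This gives (3).
\end{proof}

\subsection{Proof of Theorem \ref{filt}}
By Lemma \ref{level} we must compute the kernel of $\bH(Z)\to\bH_\cU(Z)$. Let $v\in\bH(Z)$ have degree $-h$. It comes from a unique $\tilde v\in\bH(Z_{\le h})$, with image $\bar v\in\bH(\gr_hZ)$.

Let $D^-$ (resp.\ $D^+$) be the product of the $D_\la$ with $\<2\rho,\la\><h$ (resp.\ $>h$), where those with larger $\<2\rho,\la\>$ are applied first. By Lemma \ref{operator}, $D^-$ kills $\bH_\cU(Z_{\le h-1})$ and $D^+$ kills $\bH_\cU(Z/Z_{\le h})$. Both act by nonzero scalars on each weight space of degree $-h$.

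Suppose $v\in V_\mu(\la)$ with $b(\la)\notin\cU$. By Proposition \ref{wak} we have $\bar v|_\cU=0$. So $\tilde v|_\cU$ comes from $\bH_\cU(Z_{\le h-1})$ and is killed by $D^-$. As $D^-\tilde v$ is a nonzero multiple of $\tilde v$, we get $v|_\cU=0$.

Conversely, suppose $v|_\cU=0$. Then $\bar v|_\cU$ vanishes in $\bH_\cU(Z/Z_{\le h-1})$. So it comes from $\bH_\cU(Z/Z_{\le h})$ under the connecting map, and $(D^+\bar v)|_\cU=0$. By Proposition \ref{wak}, the components of $D^+\bar v$ of weight $\la$ with $b(\la)\in\cU$ vanish. Hence so do those of $v$.\qed

\subsection{Proof of Theorem \ref{basis}}
Let $\cN\subseteq\Sht_K$ be the closed union of the Newton strata $\le[b]$, and put $h=\<2\rho,\ul(b)\>$. Let $\mu'\le\mu$ be dominant. By Theorem \ref{main} and \eqref{adjoint}, $\cN$ has codimension at least $\<\rho,\mu'-\ul(b)\>$ in the smooth stratum $\Sht_{\mu'}$ defined by $\cG_{\mu'}$.

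If $\mu'\ne\mu$, the $!$-restriction of $\cS_\mu$ to $\Sht_{\mu'}$ has constant cohomology sheaves. By parity they lie in degrees $\ge2-\<2\rho,\mu'\>$. So this stratum contributes to $H^*_\cN(\Sht_K,\cS_\mu)$ only in degrees $\ge2-h$. Therefore
\[H^{-h}_\cN(\Sht_K,\cS_\mu)\cong H^{2c}_\cN(\Sht_\mu,\Ql),\qquad c=\<\rho,\mu-\ul(b)\>.\]
The right side has a basis given by the fundamental classes of the components of codimension $c$. (In the perfect setting these classes are defined up to powers of the residue characteristic.) By Lemma \ref{comp}, these components are the closures of the $\cN_C$.

The image of the left side in $V_\mu$ is the part of degree $-h$ of the kernel of restriction to the complement of $\cN$. By Theorem \ref{filt} and \eqref{adjoint}, this is the sum of the $V_\mu(\la)$ with $\ul\le\ul(b)$ and $\<2\rho,\la\>=h$, which is $V_\mu(\ul(b))$. So the classes of the $\cN_C$ span $V_\mu(\ul(b))$. By Theorem \ref{bij} their number is $\dim V_\mu(\ul(b))$, so they form a basis.\qed

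\end{document}
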